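\documentclass[english]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\NN}{\mathbf{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\Gh}{\widehat{G}}
\newcommand{\rhobar}{\overline{\rho}}
\newcommand{\epsbar}{\overline{\varepsilon}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Inj}{Inj}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
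\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Sha}{Sha}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\loc}{loc}

\newtheorem{ithm}{Theorem}
\renewcommand{\theithm}{\Alph{ithm}}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{athm}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{para}[thm]{}

\begin{document}

\title[Equidistribution of modular points]{Equidistribution of modular points in potentially Barsotti--Tate deformation spaces.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11F33, 11F80, 11R45.}

\begin{abstract}
We prove a $p$-adic analogue, in the tame level aspect, of the Plancherel equidistribution theorem. Fix a modular mod $p$ Galois representation of a totally real field, with large image. As the level grows through a set of density one, its modular lifts with given types and a given coefficient ring, weighted by their adjoint Selmer groups, equidistribute in the potentially Barsotti--Tate deformation spaces. The limit measure is explicit and purely local. We prove the same result for Galois representations valued in any split simple adjoint group. No unproved hypothesis is used.
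\end{abstract}
\maketitle
\tableofcontents

\section*{Overview.}

The Breuil--M\'ezard conjecture expresses the idea that the geometry of a local Galois deformation space governs the modular forms which lie on it. Gee and Kisin \cite{GK} proved the conjecture for two-dimensional potentially Barsotti--Tate representations. Their argument starts from the fact that every irreducible component of such a space contains a modular point, and then compares multiplicities on the two sides.

Multiplicities do not say where on a component the modular points lie. The archimedean form of this question has a classical answer: as the level grows, the local components of automorphic representations equidistribute for Plancherel measure. The proof uses the trace formula, which gives little control over the $p$-adic position of a Hecke eigenvalue and does not see the Hodge filtration of a Galois representation.

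We answer the $p$-adic question for almost all levels. The limit is the measure obtained by counting points of the local deformation space modulo powers of a uniformiser. In place of the trace formula we use a mass formula for Galois representations with coefficients in finite rings.

\section{Introduction.}

Let $p\ge7$, let $\F$ be a field of characteristic $p$ with $s$ elements, and put $W=W(\F)$. Let $E\subset\overline{\Q}_p$ be a finite totally ramified extension of $W[1/p]$, with ring of integers $\cO$ and uniformiser $\varpi$. Let $F$ be a totally real field with $[F(\zeta_p):F]\nmid4$, and let $\rhobar:G_F\to\GL_2(\F)$ be a modular representation whose image contains $\SL_2(\F)$. All lifts of $\rhobar$ will have determinant $\psi\varepsilon^{-1}$, where $\varepsilon$ is the cyclotomic character and $\psi$ is the Teichm\"uller lift of $\epsbar\det\rhobar$.

Fix a finite set $S$ of finite places, containing those above $p$ and those where $\rhobar$ ramifies, and an inertial type $\tau_v$ for each $v\in S$. Let $\cX_v$ be the set of lifts of $\rhobar|_{G_{F_v}}$ to $\GL_2(\cO)$ which are potentially Barsotti--Tate of type $\tau_v$ if $v|p$, and which restrict to $\tau_v$ on inertia if $v\nmid p$. Then $\cX=\prod_{v\in S}\cX_v$ is a compact $E$-analytic manifold of dimension $D=3|S|+[F:\Q]$. It carries a natural measure $\nu$ of full support. When $\cO=W$ this is given on compact open sets by
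\[
\nu(U)=\lim_{m\to\infty}s^{-(m-1)D}\,\#(U\bmod \varpi^m).
\]
For ramified $\cO$ one divides by a locally constant function which is bounded by the discriminant; see \S\ref{subsec:measure}.

For an ideal $N$ of $\cO_F$, let $\cF(N)$ be the finite set of Hilbert newforms $f$ of parallel weight two such that:
\begin{itemize}
\item the Hecke eigenvalues of $f$ at the good primes outside $S$ generate $\cO$ over $W$;
\item $\rho_f$ lifts $\rhobar$, and $\rho_f|_S=(\rho_f|_{G_{F_v}})_{v\in S}$ lies in $\cX$;
\item each prime $q\notin S$ at which $f$ ramifies divides $N$ and has $\NN q\not\equiv\pm1\bmod p$.
\end{itemize}
Let $N^*$ be the set of primes $q|N$ outside $S$ with $\NN q\not\equiv\pm1\bmod p$ for which the eigenvalues of $\rhobar(\Frob_q)$ have ratio $\NN q$. Finally let $\Sha(f)$ be the Bloch--Kato Selmer group of $\ad^0\rho_f\otimes E/\cO$, modulo the classes which come from $W$-derivations of $\cO$. (There are no such classes if $\cO=W$.) Put $\eta=\prod_{i\ge1}(1-s^{-i})$. Our main result is the following.

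\begin{ithm}\label{thm:A}
There is a set of ideals $N$ of natural density one along which the following limits hold, for every continuous conjugation invariant function $\Phi:\cX\to\mathbb{C}$.
\begin{enumerate}
\item We have
\[
\frac1{2^{|N^*|}}\sum_{f\in\cF(N)}\frac{\Phi(\rho_f|_S)}{|\Sha(f)|}\longrightarrow(1-s^{-1})(1-s^{-2})\int_{\cX}\Phi\,d\nu .
\]
\item For every finite $\cO$-module $H$,
\[
\frac1{2^{|N^*|}}\sum_{f\in\cF(N),\ \Sha(f)\cong H}\Phi(\rho_f|_S)\longrightarrow\frac{\eta}{|H|\,|\Aut H|}\int_{\cX}\Phi\,d\nu .
\]
\end{enumerate}
\end{ithm}

There is no average over $N$ in this statement. There is also no hypothesis on the ramification of $p$ in $F$, on the restrictions of $\rhobar$ to the places above $p$, or on the singularities of the local deformation rings.

We note two consequences, assuming that $\cX\ne\emptyset$ and counting forms as in (1) or (2). First, take $\cO=W$ and let $v\in S$ be prime to $p$, with $\tau_v$ trivial. Then the trace of $\rho_f(\Frob_v)$ is distributed in $W$ like the trace of a Haar random lift of $\rhobar(\Frob_v)$ with the prescribed determinant. This is a $p$-adic vertical Sato--Tate law. Second, any closed nowhere dense analytic condition on $\rho_f|_S$ is satisfied by a vanishing proportion of the forms.

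Modular forms enter only through a modularity lifting theorem. What we actually prove concerns Galois representations, and holds for other groups and other Hodge types (see Theorem \ref{thm:main} for the precise statement).

\begin{ithm}\label{thm:B}
Let $G$ be a smooth affine group over $W$ whose identity component is split, simple and adjoint. Let $F$ be totally real, and let $\rhobar:G_F\to G(\F)$ be odd, and large in the sense of Definition \ref{defn:large}. Fix inertial types at the places in $S$ and regular Hodge types at the places above $p$. Then the analogues of (1) and (2) hold for the lifts of $\rhobar$ which are potentially crystalline, or potentially unramified, of these types.
\end{ithm}

The archimedean model for Theorem \ref{thm:A} is the theorem of Serre \cite{Ser97} and Conrey--Duke--Farmer \cite{CDF}. The weight in (1) is a $p$-adic counterpart of the harmonic weight $L(1,\ad f)^{-1}$. On the $p$-adic side, Buzzard and Gee \cite{BuG} have drawn attention to statistical questions about the Galois representations of eigenforms. Bao, Bergdall and Levin \cite{BBL} count, at a fixed level over $\Q$, the modular points on each component of a local deformation space.

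The closest earlier results are lifting theorems. The method of Ramakrishna \cite{Ram}, as developed in \cite{KLR,Pat,FKP,NP}, produces a global lift approximating given local lifts, at a level constructed for the purpose. It thus shows that global points are dense in local deformation spaces. It gives no count, and no information at a typical level. The shape of our answer agrees with the heuristics of Cohen--Lenstra \cite{CL} and Bhargava \cite{Bha}, and with Caruso's formula \cite{Car} for the roots of a random $p$-adic polynomial.

Our results have definite limits. We exclude ramification at primes congruent to $\pm1$ modulo $p$ outside $S$, and we say nothing about sparse sequences of levels such as the primes. For the unweighted count of all forms, (2) gives
\[
\liminf 2^{-|N^*|}|\cF(N)|\ge(1-s^{-1})\nu(\cX),
\]
but we do not prove the matching upper bound. Nor do we prove any new case of the Breuil--M\'ezard conjecture itself.

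We now outline the proof. After some preliminaries in \S\ref{sec:def}, we study in \S\ref{sec:random} what happens when a random prime is added to the level. In \S\ref{sec:mass} we count lifts of $\rhobar$ to a finite ring $A$ with prescribed behaviour at $S$, by induction on the length of $A$. The count is not a linear problem, and the natural tool, the Chebotarev theorem, only applies at primes where a representation is unramified. The key point is that a typical lift to a finite ring is unramified at a positive proportion of the primes of its own level. If we vary only those primes, the next step of the induction becomes a random system of linear equations.

The diagonal entries of this system are analogues of the spins of \cite{FIMR}, and we know nothing about them. The off-diagonal entries equidistribute by a bilinear estimate, and this turns out to be enough. Here we borrow from the doubling method of \cite{KLR}, from the work of Fouvry--Kl\"uners \cite{FK} and Smith \cite{Smi} on class groups and Selmer groups, and from Wood's moment method \cite{Woo}. Mod $p$ Selmer groups are kept small by a Markov chain argument like that of \cite{KMR}. In \S\ref{sec:equi} we pass from finite rings to $\cO$ by Hensel's lemma. The analytic input is a theorem of Lemke Oliver and Smith \cite{LOS}, which replaces the Riemann hypothesis; it is applied in Appendix \ref{app}.

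\subsection{Notation}
We write $\Frob_q$ for an arithmetic Frobenius, $G_v$ for a decomposition group, and $G_{F,\Sigma}$ for the Galois group of the maximal extension unramified at the finite places outside $\Sigma$. We fix a non-trivial character $e:\F\to\mathbb{C}^\times$. The letters $A$ and $B$ denote Artinian local $W$-algebras with residue field $\F$.

A function of the ideal $N$ \emph{converges in density} to $u$ if, for each $\epsilon>0$, it is within $\epsilon$ of $u$ on a set of natural density one. By a diagonal argument, countably many such limits become ordinary limits along a single set of density one. We write $\EE[Z;\mathcal E]$ for the expectation of $Z$ times the indicator function of the event $\mathcal E$.

\section{Deformation rings.}\label{sec:def}

Until \S\ref{subsec:hilbert}, $p$ is any odd prime and $F$ is any number field. Let $G$ be a smooth affine group scheme over $W$ whose identity component $G^0$ is split, simple and adjoint, and fix $\rhobar:G_F\to G(\F)$. Let $\g$ be the Lie algebra of $G_\F$, and put
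\[
\g'=\Hom_\F(\g,\F)(1),\qquad \Gh(A)=\ker(G(A)\to G(\F)).
\]
Let $L$ be the field cut out by $\rhobar$ and $\epsbar$, and let $\Delta=\Gal(L/F)$.

\subsection{Large residual representations}

Let $\Delta^\circ$ be the set of $\delta\in\Delta$ with the following properties: $\epsbar(\delta)\ne1$; the element $\rhobar(\delta)$ lies in a split maximal torus $T\subset G^0$; no root takes the value $1$ on it; and exactly one root $\alpha$ takes the value $\epsbar(\delta)$. This is a union of conjugacy classes.

\begin{defn}\label{defn:large}
We say that $\rhobar$ is \emph{large} if:
\begin{enumerate}
\item $\g$ and $\g'$ are non-trivial, non-isomorphic simple $\F_p[\Delta]$-modules with endomorphism ring $\F$, and $[\g,\g]=\g$;
\item $H^1(\Delta,\g)=H^1(\Delta,\g')=0$;
\item the homomorphism $\Delta\to G(\F)$ does not lift to $G(W/p^2)$;
\item $\Delta^\circ$ is not empty.
\end{enumerate}
\end{defn}

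\begin{lem}\label{lem:gl2}
For $\rhobar$ as in Theorem \ref{thm:A}, the associated representation $G_F\to\PGL_2(\F)$ is large.
\end{lem}
\begin{proof}
The group $\Delta\subset\PGL_2(\F)\times\F_p^\times$ has commutator subgroup $\PSL_2(\F)\times1$, of index prime to $p$. Over this subgroup $\g\cong\g'$ is simple with endomorphism ring $\F$. As $\epsbar\ne1$, this gives (1). Condition (2) follows from \cite[Lemma 2.48]{DDT}. Every lift of $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ to $\PGL_2(W/p^2)$ has order $p^2$, which gives (3). For (4), choose $\delta_0$ such that $b=\epsbar(\delta_0)$ has $b^4\ne1$. Then $\delta_0^2\in\PSL_2(\F)\times\{b^2\}$, so $\Delta$ contains $(\operatorname{diag}(b,b^{-1}),b^2)$, and this lies in $\Delta^\circ$.
\end{proof}

\begin{rem}
The same argument, with \cite{Vol} in place of \cite{DDT}, shows that $\rhobar$ is large if $p$ is large in terms of $G$, the image of $\rhobar$ contains that of the $\F$-points of the simply connected cover of $G^0$, and $[F(\zeta_p):F]=p-1$. Compare \cite{Pat}.
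\end{rem}

From now on $\rhobar$ is large. Let $S$ be a finite set of finite places containing those above $p$ and those where $\rhobar$ ramifies. Let $\cP$ be the set of primes outside $S$ with Frobenius in $\Delta^\circ$, and let $N^*$ be the set of primes of $\cP$ which divide $N$.

\subsection{Level raising primes}

A \emph{marking} of $q\in\cP$ is a prime $\q$ of $L$ above it. It determines a Frobenius $\delta\in\Delta^\circ$, and hence $T$ and $\alpha$ as above. The operator $\Ad\rhobar(\delta)-1$ is invertible on $\g/\operatorname{Lie}T_\F$. By induction on the length of $A$, conjugation therefore gives a bijection
\begin{equation}\label{eq:conj}
\Gh(A)/\widehat T(A)\times\{t\in T(A):t\equiv\rhobar(\delta)\}\longrightarrow\{g\in G(A):g\equiv\rhobar(\delta)\}.
\end{equation}
Let $\varphi\in G_q$ lift $\Frob_q$, let $\sigma$ generate tame inertia, and let $u_\alpha$ be the root subgroup.

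\begin{lem}\label{lem:local}
Let $\rho$ be a lift of $\rhobar|_{G_q}$ to $A$, conjugated so that $t=\rho(\varphi)\in T(A)$. Then $\rho$ is tame, and $\rho(\sigma)=u_\alpha(b)$ for some $b\in\m_A$ with $(\alpha(t)-\NN q)b=0$. Every such pair $(t,b)$ defines a lift.
\end{lem}
\begin{proof}
Inertia maps to the $p$-group $\Gh(A)$, so $\rho$ is tame. Let $\mathfrak a$ be a minimal non-zero ideal of $A$, where we may assume $A\neq\F$. By induction $\rho(\sigma)=u_\alpha(b)\exp(Y)$, where $Y\in\g\otimes\mathfrak a$ has no $\alpha$-component. The relation $\varphi\sigma\varphi^{-1}=\sigma^{\NN q}$ says that $(\alpha(t)-\NN q)b=0$ and $(\Ad t-\NN q)Y=0$. The second equation forces $Y=0$. The converse is clear.
\end{proof}

\begin{para}\label{para:ab}
Put $a_q(\rho)=\alpha(t)/\NN q-1\in\m_A$. This does not depend on any of our choices. Lifts with $a_q=0$ form Ramakrishna's deformation condition \cite{Ram,Pat}, which is formally smooth by the lemma.

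Taking $A=\F[\epsilon]$ gives a linear form $a_q$ on $H^1(G_q,\g)$. Its kernel has dimension $h^0(G_q,\g)$, and it is non-zero on the hyperplane of unramified classes. If $\m_A\mathfrak a=0$ and $c$ is a cocycle with values in $\g\otimes\mathfrak a$, then
\[
a_q(\exp(c)\rho)=a_q(\rho)+a_q(c).
\]

The unramified classes in $H^1(G_q,\g')$ form the line $\g'/(\delta-1)\g'$. For each $\delta\in\Delta^\circ$ fix an isomorphism of this line with $\F$. Evaluation at Frobenius then gives a number $a'_\q(\phi)\in\F$ for each class $\phi$ unramified at $q$. Define a linear form $b_\q$ on $H^1(G_q,\g)$ by writing the local Tate pairing as
\[
\langle c,\phi\rangle_q=b_\q(c)\,a'_\q(\phi)\qquad(\phi\text{ unramified}).
\]
Its kernel is the space of unramified classes.
\end{para}

\subsection{Global deformations}

\begin{para}\label{para:global}
A \emph{deformation} to $A$ is a $\Gh(A)$-conjugacy class of lifts of $\rhobar$. For a finite set $M\subset\cP$, we say that it has \emph{level} $M$ if it is unramified outside $S\cup M$ and has $a_q=0$ for all $q\in M$. It need not be ramified at the primes of $M$, and there is no condition at $S$. Since $H^0(G_F,\g)=0$, the group $\Gh(A)$ acts freely on lifts, and deformations of level $M$ are represented by a ring $R_M$. A deformation is \emph{full} if the map $R_M\to A$ is surjective. We use the same word for any finitely ramified deformation, and for deformations to $\cO$.

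Let $\Sel_M\subset H^1(G_{F,S\cup M},\g)$ be the tangent space of $R_M/p$, and let $r(M)$ be its dimension. Let $\Lambda$ be the completed tensor product of the universal lifting rings at the places of $S$. Put
\[
h_\infty=\sum_{v|\infty}h^0(G_v,\g),\qquad h_S=\sum_{v\in S}h^0(G_v,\g),\qquad D=|S|\dim\g+h_\infty .
\]
Let $\cL=\cL(M)$ be the Selmer structure which is $0$ at $S$, is $\ker a_q$ at each $q\in M$, and is unramified elsewhere. The Greenberg--Wiles formula reads
\begin{equation}\label{eq:GW}
\dim H^1_{\cL}(F,\g)+h_S=\dim H^1_{\cL^\perp}(F,\g')-h_\infty .
\end{equation}
\end{para}

\begin{lem}\label{lem:pres}
A choice of universal lift makes $R_M$ a $\Lambda$-algebra of the form $\Lambda[[z_1,\dots,z_g]]/(f_1,\dots,f_{g+D})$, with $g\le r(M)+D$.
\end{lem}
\begin{proof}
Let $R^\square_M$ be the ring of deformations framed at the places of $S$. The conditions at $M$ are formally smooth. So the usual obstruction argument (as in \cite[\S2.2]{CHT}) presents $R_M^\square$ over $\Lambda$ with $g=\dim H^1_\cL(F,\g)+h_S$ generators and $\dim H^1_{\cL^\perp}(F,\g')=g+h_\infty$ relations. Now $R^\square_M$ is a power series ring over $R_M$ in $|S|\dim\g$ variables, and we set these to zero.
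\end{proof}

\begin{lem}\label{lem:image}
Let $\rho$ be a full deformation to $A$, and let $0\ne\phi\in H^1(G_F,\g')$. Then for each $m$ the homomorphism
\[
G_L\longrightarrow\Gh(A)\times\g'\times\Gal(L(\mu_{p^m})/L)
\]
given by $\rho$, $\phi$ and $\varepsilon$ is surjective.
\end{lem}
\begin{proof}
By Definition \ref{defn:large}(1), the image of $G_L$ in $\Gh(A/\m_A^2)=\g\otimes\m_A/\m_A^2$ is $\g\otimes V$ for a subspace $V$. If $V$ is proper, then $\rho$ factors through $\Delta$ over some quotient of $A$ of length two. This quotient is not $W/p^2$, by (3). It is not $\F[\epsilon]$, by (2) and fullness. So $V$ is everything, and taking commutators gives $\rho(G_L)=\Gh(A)$.

By (1) and (2), $\phi$ maps $G_L$ onto $\g'$. As groups with an action of $G_F$, the three factors have chief factors $\g$, $\g'$ and $\F_p$ respectively. These are pairwise distinct, so Goursat's lemma finishes the proof.
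\end{proof}

\begin{para}\label{para:S0}
By Definition \ref{defn:large}(2) and the Chebotarev theorem, there is a finite set $S_0\supset S$ such that no non-zero class in $H^1(G_{F,S_0},\g)$ or $H^1(G_{F,S_0},\g')$ is trivial at every place of $S_0$. Fix one. Poitou--Tate duality has three consequences.
\begin{itemize}
\item For finite $\Sigma\supset S_0$, the group $H^2(G_{F,\Sigma},\g)$ injects into $\bigoplus_{v\in\Sigma}H^2(G_v,\g)$.
\item For each marked prime $\q$ outside $S_0$ there is a class $c_\q\in H^1(G_{F,S_0\cup\{q\}},\g)$ with $b_\q(c_\q)=1$.
\item There is also a class $c'_\q\in H^1(G_{F,S_0\cup\{q\}},\g')$ with $\langle c,c'_\q\rangle_q=a_q(c)$ for all $c$ unramified at $q$.
\end{itemize}
We fix such classes $c_\q$ and $c'_\q$. Both are ramified at $q$.
\end{para}

\subsection{The local measure}\label{subsec:measure}

\begin{para}\label{para:charts}
Write $\Lambda$ as a quotient of $W[[x_1,\dots,x_n]]$, so that its $\cO$-points lie in $(\varpi\cO)^n$. Let $\cX\subset\Hom(\Lambda,\cO)$ be a compact $E$-analytic submanifold of $E^n$ of dimension $D$, stable under conjugation by $\Gh(\cO)^S$. For $x\in\cX$, let $\Theta_x$ be the intersection of $\cO^n$ with the tangent space at $x$. Fix $t_0\ge 0$ with $\varpi^{t_0}\Omega_{\cO/W}=0$.

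By compactness there is an $r_0\ge t_0+2$ with the following property. For every $x\in\cX$,
\[
\cX\cap(x+\varpi^{r_0}\cO^n)=\{x+\varpi^{r_0}\gamma_x(u):u\in\cO^D\},
\]
where $\gamma_x$ is a power series without constant term, its linear part maps $\cO^D$ isomorphically to $\Theta_x$, and its coefficients of degree $j$ are divisible by $\varpi^{j-1}$. So if $U\subset\cX$ is compact and open, and $U_m$ is its image modulo $\varpi^m$, then
\[
\nu_0(U)=s^{-(m-1)D}|U_m|
\]
is independent of large $m$. This is the measure of Serre \cite{Ser81} and Oesterl\'e \cite{Oes}.

Let $\cD_x$ be the finite group of $W$-derivations $\partial:\cO\to E/\cO$ for which $\partial x\in\Theta_x\otimes E/\cO$. It is a locally constant function of $x$. It is conjugation invariant, because $\Theta_x$ contains the directions along the orbit of $x$. We define
\[
d\nu(x)=|\cD_x|^{-1}\,d\nu_0(x).
\]
\end{para}

\begin{para}\label{para:sel}
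Let $\rho:R_M\to\cO$ be a full deformation whose restriction $x=\rho|_S$ lies in $\cX$. Let $\Sel(\rho)$ be the group of $W$-derivations $R_M\to E/\cO$ at $\rho$ whose restriction to $\Lambda$ lies in $\Theta_x\otimes E/\cO$. This is the Selmer group of $\ad\rho\otimes E/\cO$ for the local conditions given by the tangent spaces. The map $\partial\mapsto\partial\circ\rho$ embeds $\cD_x$ in it, and we put $\Sha(\rho)=\Sel(\rho)/\cD_x$.
\end{para}

\section{Random levels}\label{sec:random}

\subsection{Boxes}

\begin{para}
Let $X$ be large, and put $\ell=\log\log X$ and $X_0=\exp\exp\sqrt\ell$. A quantity is \emph{negligible} if it is $O((\log X)^{-C})$ for every $C$. A \emph{cell} is the set of primes of $\cP$ whose norms lie in one of the intervals
\[
\bigl(X_0(1+1/\log X)^j,\ X_0(1+1/\log X)^{j+1}\bigr]\subset(X_0,2X].
\]
A \emph{random prime} of a cell is chosen uniformly, and is then given a uniformly random marking.

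A \emph{box} consists of a finite set $M_0\subset\cP$ and distinct cells $I_1,\dots,I_n$ which do not meet $M_0$. Its \emph{random level} is $M=M_0\cup\{q_1,\dots,q_n\}$, where the $q_i\in I_i$ are independent. We require that $|M_0|+n\le3\ell$, and that $\NN M=\prod_{q\in M}\NN q$ is always at most $X$.
\end{para}

The next result is proved in Appendix \ref{app}.

\begin{prop}\label{prop:good}
Fix $d\ge1$. For each large $X$ there is a collection of finite sets of primes, called \emph{good}, which is closed under taking subsets and has the following properties.
\begin{enumerate}
\item Let $M$ be good, with $\NN M\le4X^2$. Let $K/F$ be a Galois extension of degree at most $d$ which contains $L$ and is unramified outside $S_0\cup M$. Choose a random prime of a cell, and a random prime of $K$ above it. Up to a negligible error, its Frobenius is uniformly distributed on the preimage of $\Delta^\circ$.
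\item Except with negligible probability, two independent random primes of the same cell are distinct and form a good set.
\item The set $N^*$ is good for all but $o(X)$ ideals $N$ of norm at most $X$.
\item All but $o(X)$ of these ideals can be partitioned into classes, on each of which $N^*$ is distributed as the random level of a box with $|M_0|\le\ell^{2/3}$ and $n\ge\kappa\ell$. Here $\kappa>0$ is a constant.
\end{enumerate}
\end{prop}

We always take $d$ large in terms of the finitely many rings $A$ under discussion.

\begin{cor}\label{cor:uniform}
Let $M$ be as in (1). Let $\rho$ be a full deformation to $A$ and let $\phi\in H^1(G_F,\g')$, both unramified outside $S_0\cup M$. Let $\q$ be a random prime of a cell. Up to a negligible error, $a_q(\rho)$ is uniform on $\m_A$; and if $\phi\ne0$, then $(a_q(\rho),a'_\q(\phi))$ is uniform on $\m_A\times\F$.
\end{cor}
\begin{proof}
Condition on the Frobenius in $\Delta$ and on the image of $\NN q$ in $A$. By Lemma \ref{lem:image}, $\rho(\Frob_q)$ is then uniform in a coset of $\Gh(A)$, and if $\phi\ne0$ then $\phi(\Frob_q)$ is uniform and independent of it. Now use \eqref{eq:conj} and the surjectivity of $\alpha:\widehat T(A)\to1+\m_A$.
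\end{proof}

In particular this applies to a non-zero class in $H^1(G_F,\g)$, viewed as a full deformation to $\F[\epsilon]$.

\subsection{Selmer ranks}

Put $V(r)=(r!)^2$.

\begin{lem}\label{lem:drift}
We have $r(M\cup\{q\})\le r(M)+1$ for all $M$ and $q$. There is a constant $C$ such that, for large $X$, the random level $M$ of any box satisfies
\[
\EE[V(r(M));\,M\text{ good}]\le(3/4)^nV(r(M_0))+C.
\]
\end{lem}
\begin{proof}
Let $q\notin M$. The intersection of $\Sel_M$ and $\Sel_{M\cup\{q\}}$ is the kernel of $a_q$ on the first group, and the kernel of $b_\q$ on the second. So the rank rises by at most one, and it can rise only if $a_q$ vanishes on $\Sel_M$.

Let $\Sel'_M\subset H^1(G_{F,S\cup M},\g')$ be the dual Selmer group of $\Sel_M$. By the Greenberg--Wiles formula, its dimension differs from $r(M)$ by a constant. For $c\in\Sel_{M\cup\{q\}}$ and $\phi\in\Sel'_M$, global reciprocity gives $b_\q(c)a'_\q(\phi)=0$. So the rank falls if $a_q$ is non-zero on $\Sel_M$ and $a'_\q$ is non-zero on $\Sel'_M$.

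Now let $M$ be a good subset of a level of the box, and let $\q$ be random in a further cell. Put $r=r(M)$, which is $O(\ell)$. By Corollary \ref{cor:uniform}, the probability of a rise is at most
\[
s^{-r}\sum_{c\in\Sel_M}\EE\,e(a_q(c))=s^{-r}+O(1/\log X).
\]
If $r$ is large then both Selmer groups are non-zero, and the probability of a fall is at least $(1-1/s)^2-o(1)\ge2/5$. So for $r$ beyond a fixed bound,
\[
\frac{\EE\,V(r(M\cup\{q\}))}{V(r)}\le1-\tfrac25(1-r^{-2})+(r+1)^2\bigl(s^{-r}+O(1/\log X)\bigr)\le\tfrac34 .
\]
Thus $\EE\,V(r(M\cup\{q\}))\le\frac34V(r)+O(1)$ for all $r$. Add the primes $q_i$ one at a time, using that subsets of good sets are good.
\end{proof}

\subsection{Linking numbers}

We regard $a_q(c_{\q'})$ as a linking number of the primes $q$ and $q'$.

\begin{lem}\label{lem:bilinear}
Let $\q$ and $\q'$ be independent random primes of distinct cells. Let $\xi,\xi'\in\F$ with $\xi\ne0$. Then
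\[
\EE\bigl[u(\q)\,u'(\q')\,e\bigl(\xi a_q(c_{\q'})+\xi'a_{q'}(c_\q)\bigr)\bigr]
\]
is negligible, uniformly in all functions $u,u'$ of absolute value at most $1$.
\end{lem}
\begin{proof}
Global reciprocity for $c_\q$ and $c'_{\q'}$ gives
\[
a_{q'}(c_\q)=-a'_\q(c'_{\q'})-\sum_{v\in S_0}\langle c_\q,c'_{\q'}\rangle_v .
\]
There are boundedly many possibilities for the restriction of $c_\q$ to the places of $S_0$. After we fix it, the sum over $S_0$ can be absorbed into $u'$. By the Cauchy--Schwarz inequality in $\q$, it is then enough to bound
\[
\EE_{\q',\q''}\Bigl|\EE_\q\,e\bigl(\xi a_q(c_{\q'}-c_{\q''})-\xi'a'_\q(c'_{\q'}-c'_{\q''})\bigr)\Bigr|,
\]
where $\q''$ is an independent copy of $\q'$. By Proposition \ref{prop:good}(2) we may assume that $q'\ne q''$ and that $\{q',q''\}$ is good. Both differences are then ramified at $q'$, and so are non-zero. The inner expectation is negligible by Corollary \ref{cor:uniform}.
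\end{proof}

\section{The mass formula}\label{sec:mass}

\subsection{Statement}

Let $x=(x_v)_{v\in S}$ be an $A$-point of $\Lambda$. A \emph{framed deformation over $x$} is a $\Gh(A)$-orbit of tuples $(\rho,(g_v)_{v\in S})$, where $\rho$ lifts $\rhobar$, $g_v\in\Gh(A)$, and $g_v\rho|_{G_v}g_v^{-1}=x_v$. Let $n_M(x)$ be the number of these for which $\rho$ is full and of level $M$. Since $R_M$ has $r(M)$ generators over $W$,
\begin{equation}\label{eq:trivial}
n_M(x)\le|\m_A|^{r(M)+D}.
\end{equation}

\begin{thm}\label{thm:mass}
For every $A$ and $x$, the average $2^{-|N^*|}\sum_{M\subset N^*}n_M(x)$ converges in density to $|\m_A|^{-h_\infty}$.
\end{thm}

Each deformation has $|\m_A|^{|S|\dim\g}$ framings. Summing over $x$ gives the form which we will use.

\begin{cor}\label{cor:mass}
Let $\cU\subset\Hom(\Lambda,A)$ be stable under conjugation. Count the pairs $(M,\rho)$ with $M\subset N^*$ and $\rho$ a full deformation to $A$ of level $M$ with $\rho|_S\in\cU$. This number, divided by $2^{|N^*|}$, converges in density to $|\cU|\,|\m_A|^{-D}$.
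\end{cor}

\subsection{Varying finitely many primes}

Fix $r_1\ge0$. A \emph{$k$-family} is a sequence of boxes, with $X\to\infty$, for which $n=k$, $r(M_0)\le r_1$, and the random level is good with probability tending to one. Omitting a cell from a $k$-family gives a $(k-1)$-family.

\begin{prop}\label{prop:key}
There are numbers $\epsilon_k\to0$, depending on $A$ and $r_1$, such that every $k$-family satisfies
\[
\limsup_{X\to\infty}\bigl|\EE\,n_M(x)-|\m_A|^{-h_\infty}\bigr|\le\epsilon_k .
\]
\end{prop}

\begin{proof}
We write $o(1)$ for a quantity which tends to zero along the family. We write $u\approx u'$ if $\limsup|u-u'|$ has a bound which is independent of the family and tends to zero as $k\to\infty$. Since $r(M)\le r_1+k$, all our counts are bounded along the family, by \eqref{eq:trivial}. Levels which are not good therefore contribute $o(1)$, and we ignore them. By Lemma \ref{lem:drift}, $\EE\,V(r(M))$ is then bounded independently of $k$, and so is $\EE\,n_M(x)^2$.

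We use induction on the length of $A$, the case $A=\F$ being trivial. Let $\mathfrak a\cong\F$ be a minimal non-zero ideal, let $B=A/\mathfrak a$, and let $x_B$ be the reduction of $x$. For a deformation $\beta$ to $B$, let $J(\beta)$ be the set of $i\le k$ such that $\beta$ is unramified at $q_i$.

\smallskip
\emph{Step 1: $J(\beta)$ is large.} Let $\beta$ run over the objects counted by $n_M(x_B)$. Those with $i\in J(\beta)$ are the objects of level $M\setminus\{q_i\}$ with $a_{q_i}(\beta)=0$. By Corollary \ref{cor:uniform} and induction, their expected number is $\approx|\m_B|^{-h_\infty-1}$. Similarly, the expected number with two given indices in $J(\beta)$ is $\approx|\m_B|^{-h_\infty-2}$. Expanding the square, we find
\[
\EE\sum_\beta\Bigl(\frac{|J(\beta)|}k-\frac1{|\m_B|}\Bigr)^2\approx0 .
\]
Put $\gamma=1/(4|\m_B|)$. The probability that some $\beta$ has $|J(\beta)|<2\gamma k$ is thus $\approx0$. By Cauchy--Schwarz, the lifts of such $\beta$ contribute $\approx0$ to $\EE\,n_M(x)$.

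\smallskip
\emph{Step 2: lifting one $\beta$.} Fix $J\subset\{1,\dots,k\}$ with $|J|\ge2\gamma k$. Condition on the primes $q_i$ with $i\notin J$, and put
\[
M_J=M\setminus\{q_j:j\in J\},\qquad\Sigma=S_0\cup M_J,\qquad\cL=\cL(M_J).
\]
Let $\beta$ be an object counted by $n_{M_J}(x_B)$. Let $\lambda(\beta)$ be the number of objects counted by $n_M(x)$ which reduce to $\beta$. We claim that its expectation over the primes $\q_j$, $j\in J$, is
\begin{equation}\label{eq:step2}
|\m_B|^{-|J|}\Bigl(s^{-h_\infty}+O\bigl(k\,s^{r(M_J)-|J|}\bigr)\Bigr),
\end{equation}
up to an error whose mean is $o(1)$.

At each $v\in\Sigma$, the restriction of $\beta$ has a lift to $A$ of the required kind: conjugate to $x_v$ if $v\in S$, with $a_v=0$ if $v\in M_J$, and unramified otherwise. By \ref{para:S0}, $\beta$ has a global lift $\rho^0$ which is unramified outside $\Sigma$. The deformations which lift $\beta$ and are unramified outside $\Sigma\cup M$ are then given, without repetition, by
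\[
\rho=\exp\Bigl(h+\sum_{i\in J}t_ic_{\q_i}\Bigr)\rho^0,\qquad h\in H^1(G_{F,\Sigma},\g),\quad t\in\F^J .
\]
The conditions at $\Sigma$ say that
\begin{equation}\label{eq:sigma}
\loc_\Sigma\Bigl(h+\sum_i t_ic_{\q_i}\Bigr)\in w+\bigoplus_{v\in\Sigma}\cL_v ,
\end{equation}
for an element $w$ which does not depend on the $\q_j$. Each solution has $s^{h_S}$ framings over $x$ which lift that of $\beta$. By Poitou--Tate duality, global reciprocity and \eqref{eq:GW}, the number of framed solutions of \eqref{eq:sigma} with a given $t$ is
\begin{equation}\label{eq:count}
s^{-h_\infty}\sum_{\phi\in H^1_{\cL^\perp}(F,\g')}e\Bigl(\langle w,\phi\rangle_\Sigma+\sum_it_ia'_{\q_i}(\phi)\Bigr).
\end{equation}
In particular it is $O(s^{r(M_J)})$. The remaining conditions are $a_{q_j}(\rho)=0$ for $j\in J$. The $j$-th of these has indicator function
\begin{equation}\label{eq:indicator}
1[a_{q_j}(\beta)=0]\cdot\frac1s\sum_{\xi_j\in\F}e\Bigl(\xi_j\Bigl(a_{q_j}(\rho^0)+a_{q_j}(h)+\sum_it_ia_{q_j}(c_{\q_i})\Bigr)\Bigr);
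\end{equation}
note that $a_{q_j}(\rho^0)\in\mathfrak a=\F$ when $a_{q_j}(\beta)=0$.

Suppose first that $t$ vanishes outside one index $i$. Condition on $\q_i$ as well. Each full solution of \eqref{eq:sigma} is unramified at the other $q_j$. By Corollary \ref{cor:uniform}, it satisfies the conditions there with probability $|\m_A|^{1-|J|}+o(1)$. There are $O(k)$ such $t$, and $|\m_A|=s|\m_B|$. So these terms are absorbed by the error in \eqref{eq:step2}.

Now suppose that $t$ has at least two non-zero entries. Then $\rho$ is ramified at a prime where $\beta$ is not. It is therefore full, since a proper subalgebra of $A$ which surjects onto $B$ is isomorphic to $B$. Multiply out the expressions \eqref{eq:indicator}, and consider the term indexed by $\xi\in\F^J$.

If $\xi\ne0$, there are indices $i\ne j$ with $\xi_jt_i\ne0$. Sum over all $h$, and detect \eqref{eq:sigma} by characters. Since $|\Sigma|=O(\ell)$, this produces $(\log X)^{O(1)}$ expressions of the form
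\[
\EE\Bigl[\prod_{l\in J}u_l(\q_l)\cdot e\Bigl(\sum_{l\ne l'}\xi_lt_{l'}a_{q_l}(c_{\q_{l'}})\Bigr)\Bigr],\qquad|u_l|\le1 .
\]
The unknown diagonal terms $a_{q_l}(c_{\q_l})$ have gone into the $u_l$. Fix all the primes except $\q_i$ and $\q_j$. Lemma \ref{lem:bilinear} shows that each expression is negligible, and hence so is their sum.

If $\xi=0$, we get $s^{-|J|}$ times the expectation of \eqref{eq:count} on the event that $a_{q_j}(\beta)=0$ for all $j\in J$. Since $t\ne0$, each of the $(\log X)^{O(1)}$ terms with $\phi\ne0$ is negligible, by Corollary \ref{cor:uniform}. The term $\phi=0$ gives $s^{-|J|}|\m_B|^{-|J|}s^{-h_\infty}+o(1)$. There are $s^{|J|}-O(k)$ such vectors $t$, and \eqref{eq:step2} follows.

\smallskip
\emph{Step 3: summation.} Let $n_J$ be the number of objects counted by $n_{M_J}(x_B)$ which are ramified at every $q_i$ with $i\notin J$. By Corollary \ref{cor:uniform}, Step 1 and induction,
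\[
\sum_{|J|\ge2\gamma k}|\m_B|^{-|J|}\,\EE\,n_J\approx\EE\,n_M(x_B)\approx|\m_B|^{-h_\infty}.
\]
Sum \eqref{eq:step2} over these $J$ and $\beta$. The main terms give $\approx|\m_A|^{-h_\infty}$. The error terms with $r(M_J)\le\gamma k$ give $O(ks^{-\gamma k})$. For each $J$, the probability that $r(M_J)>\gamma k$ is $O(1/V(\lfloor\gamma k\rfloor))$, by Lemma \ref{lem:drift}. By \eqref{eq:trivial}, the remaining error terms give at most $e^{O(k)}/V(\lfloor\gamma k\rfloor)$. Both bounds tend to zero.
\end{proof}

\subsection{Individual levels}

\begin{proof}[Proof of Theorem \ref{thm:mass}]
Choose $N$ uniformly among the ideals in Proposition \ref{prop:good}(4), and let $M$ and $M'$ be independent uniformly random subsets of $N^*$. If we condition on the class of $N$ and on which positions in the box belong to $M$, then $M$ is the random level of a smaller box. Apply Lemma \ref{lem:drift} and average over the positions. This gives
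\begin{equation}\label{eq:tight}
\EE[V(r(M));\,N^*\text{ good}]\le(7/8)^{\kappa\ell}\,V\bigl(r(\emptyset)+\lfloor\ell^{2/3}\rfloor\bigr)+C=C+o(1).
\end{equation}
Put $Z_M=n_M(x)-|\m_A|^{-h_\infty}$. By \eqref{eq:trivial} and \eqref{eq:tight}, $\EE[Z_M^4;\,N^*\text{ good}]=O(1)$. By Proposition \ref{prop:good}(3) and Chebyshev's inequality, it is enough to show that $\EE[Z_MZ_{M'};\,N^*\text{ good}]\to0$.

Fix $r_1$ and $k$. With probability $1-o(1)$, at least $k$ of the cells of the box have their prime in $M\setminus M'$. Let $q_1,\dots,q_k$ be the primes in the first $k$ such cells, put $M^\flat=M\setminus\{q_1,\dots,q_k\}$, and condition on everything except the $q_i$. By Markov's inequality there is a function $\theta(X)\to0$ such that, with probability $1-o(1)$, the conditional probability that $N^*$ is not good is at most $\theta(X)$.

Let $\mathcal E$ be the event that all this holds and that $r(M^\flat),r(M')\le r_1$. It does not depend on the $q_i$. The estimate \eqref{eq:tight} also holds for $M^\flat$, so $\mathcal E$ fails with probability $O(1/V(r_1))+o(1)$. By Cauchy--Schwarz, its complement contributes $O(V(r_1)^{-1/2})+o(1)$ to our expectation.

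On $\mathcal E$, the value $Z_{M'}$ does not depend on the $q_i$ and is bounded in terms of $r_1$. The value $Z_M$ is bounded in terms of $r_1$ and $k$. By Proposition \ref{prop:key}, its conditional expectation has size at most $\epsilon_k+o(1)$; this is uniform, since a sequence of exceptions would form a $k$-family. So $\mathcal E$ contributes $O_{r_1}(\epsilon_k)+o(1)$. Now let $X$, then $k$, then $r_1$ tend to infinity.
\end{proof}

\section{Equidistribution}\label{sec:equi}

\subsection{The general theorem}

Let $\cX$ be as in \ref{para:charts}. Let $\cF(N)$ now be the set of pairs $(M,\rho)$, where $M\subset N^*$ and $\rho$ is a full deformation to $\cO$ of level $M$ with $\rho|_S\in\cX$. If $\Sha(\rho)$ is infinite, we put $1/|\Sha(\rho)|=0$.

\begin{thm}\label{thm:main}
Suppose that $\rhobar$ is large. Then the limits (1) and (2) of Theorem \ref{thm:A}, with the sums taken over $(M,\rho)\in\cF(N)$, hold along a set of ideals of density one, for all continuous conjugation invariant $\Phi$.
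\end{thm}

This is the precise form of Theorem \ref{thm:B}. Indeed, potentially crystalline and potentially unramified lifting rings of fixed type have regular generic fibre \cite{Kis08,BG}. When the Hodge types are regular and $\rhobar$ is odd, their dimensions add up to $D$.

Invariant locally constant functions are dense among the $\Phi$, and there are only countably many compact open sets. We may therefore shrink $\cX$ and assume that $\Phi=1$, that $\cX\ne\emptyset$, and that $\cD_x=\cD$ is constant. It is then enough to prove convergence in density.

\subsection{Approximate points}

\begin{para}
For each $M$ fix a presentation as in Lemma \ref{lem:pres}, and lift the $f_i$ to $W[[x,z]]$. Put $Y=\cX\times(\varpi\cO)^g$, a manifold of dimension $g+D$. The deformations to $\cO$ of level $M$ with $\rho|_S\in\cX$ are the zeros of the map $f=(f_i):Y\to\cO^{g+D}$. For $y=(x,z)\in Y$, let $J_y$ be the derivative of $f$ on the lattice $\Theta_x\oplus\cO^g$, and put
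\[
\Sel(y)=\ker(J_y\otimes E/\cO)\subset(E/\cO)^{n+g}.
\]

Fix $t\ge1$, and put $t'=t+t_0$ and $m=r_0+2t'$. An \emph{approximate point} is the class modulo $\varpi^m$ of a point $y\in Y$ with $f(y)\equiv0\bmod\varpi^m$, whose coordinates generate $\cO$ over $W$. It is the same thing as a full deformation $\rho_y$ to $\cO/\varpi^m$ of level $M$ with $\rho_y|_S\in\cX_m$.

Derivations of $\cO$ kill $\varpi^{t_0+1}\cO$. So for such a $y$ the map $\partial\mapsto\partial y$ embeds $\cD$ in $\Sel(y)$, and we put $\Sha(y)=\Sel(y)/\cD$. At a zero of $f$ these are the groups of \ref{para:sel}. The group $\Sel(y)[\varpi^{t'}]$ and its subgroup $\cD$ depend only on $y$ modulo $\varpi^{r_0+t'}$. Hence so does $\Sha(y)[\varpi^t]$.
\end{para}

\begin{lem}\label{lem:hensel}
Suppose that $\varpi^{t-1}H=0$. The number of approximate points with $\Sha(y)[\varpi^t]\cong H$ is $|\cD|\,|H|$ times the number of full deformations $\rho$ to $\cO$ of level $M$ with $\rho|_S\in\cX$ and $\Sha(\rho)\cong H$.
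\end{lem}
\begin{proof}
For such a $y$ we have $\Sha(y)\cong H$. So $\varpi^{t'}J_y^{-1}$ is integral, and the cokernel of $J_y$ has order $|\cD||H|$. The chart of \ref{para:charts} identifies the points of $Y$ congruent to $y$ modulo $\varpi^{r_0+t'}$ with the $u\in\varpi^{t'}\cO^{g+D}$. In this chart
\[
f=f(y)+\varpi^{r_0}J_y\bigl(u+\vartheta(u)\bigr),
\]
where $\vartheta(0)=0$ and $|\vartheta(u)-\vartheta(u')|\le|\varpi|\,|u-u'|$. Thus $u\mapsto u+\vartheta(u)$ is a bijective isometry of the ball. Since $m=r_0+2t'$, the ball contains exactly one zero of $f$, and exactly $|\operatorname{coker}J_y|$ approximate points. All of these have the same group $\Sha$.
\end{proof}

\begin{lem}\label{lem:bezout}
We have $\sum_\rho|\Sha(\rho)|^{-1/2}=O(V(r(M)))$, where $\rho$ runs over the full deformations to $\cO$ of level $M$ with $\rho|_S\in\cX$.
\end{lem}
\begin{proof}
Cover $\cX$ by finitely many charts. This covers $Y$ by the same number of copies of $\cO^{g+D}$, on each of which the coefficients of $f$ of degree $j$ are divisible by $\varpi^j$.

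Consider the zeros whose group $\Sel$ is killed by $\varpi^i$, and put $i'=i+r_0$. In our coordinates, $\varpi^{i'}$ times the inverse Jacobian is integral at these zeros. So they are distinct modulo $\varpi^{i'+1}$. Discard the terms of $f$ of degree greater than $2i'$. By Hensel's lemma, each of our zeros is congruent modulo $\varpi^{i'+1}$ to a simple zero of the resulting polynomial system. By B\'ezout's theorem there are therefore $O((2i')^{g+D})$ of them.

If $\Sel(\rho)$ has exponent exactly $\varpi^i$, then $|\Sha(\rho)|\ge s^{i-t_0}$. So the sum in the lemma is at most a constant times
\[
\sum_{i\ge0}s^{-i/2}(2i+2r_0)^{g+D}\le e^{O(g+1)}(g+D)!\,.
\]
This is $O(V(r(M)))$, since $g\le r(M)+D$.
\end{proof}

\subsection{Selmer groups of approximate points}

Let $\mu_N(H)$ be the number of approximate points with $\Sha(y)[\varpi^t]\cong H$, summed over $M\subset N^*$ and divided by $2^{|N^*|}\nu_0(\cX)$. We write $\Inj(H,H')$ for the number of injective $\cO$-linear maps $H\to H'$.

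\begin{lem}\label{lem:moments}
For each finite $\cO/\varpi^t$-module $H$, the sum $\sum_{H'}\mu_N(H')\Inj(H,H')$ converges in density to $1$.
\end{lem}
\begin{proof}
Write $H=\cO^k/\Gamma$. Put $Q=(E/\cO)^k$, and let $H^*\subset Q$ be the annihilator of $\Gamma$. For an approximate point $y$, the number $|\cD|^k\Inj(H,\Sha(y))$ counts the tuples $v\in\Sel(y)^k$ with
\begin{equation}\label{eq:rel}
\{a\in\cO^k:a\cdot v\in\cD\}=\Gamma .
\end{equation}
Such a $v$ is killed by $\varpi^{t'}$.

Any $v\in\Sel(y)[\varpi^{t'}]^k$ is a derivation of $R_M$, and so defines a homomorphism
\[
\rho_y+v:R_M\longrightarrow\cO/\varpi^m\oplus Q[\varpi^{t'}]
\]
to a square zero extension. A combination $a\cdot v$ lies in $\cD$ if and only if it kills $\ker\rho_y$. So \eqref{eq:rel} says that $v(\ker\rho_y)=H^*$. Equivalently, the image of $\rho_y+v$ is
\[
A_\partial=\{(a,h):h\equiv\partial a\bmod H^*\}
\]
for a unique $W$-derivation $\partial:\cO\to Q/H^*$.

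Let $\cU_\partial$ be the set of $A_\partial$-points of $\Lambda$ of the form $x+u$, with $x\in\cX_m$ and $u\in\Theta_x\otimes Q$. It is stable under conjugation, since $\cX$ is. We have shown that the pairs $(y,v)$ correspond to the full deformations to the various $A_\partial$ with restriction in $\cU_\partial$.

The maximal ideal of $A_\partial$ has order $s^{m-1}|H|$. A given $x$ occurs in $\cU_\partial$ if and only if $\partial x\in\Theta_x\otimes Q/H^*$, and it then occurs with $|H|^D$ values of $u$. As $Q/H^*\cong(E/\cO)^k$, this happens for exactly $|\cD|^k$ derivations $\partial$. By Corollary \ref{cor:mass}, the number of triples $(M,y,v)$, divided by $2^{|N^*|}$, converges in density to
\[
|\cD|^k\,|\cX_m|\,|H|^D\,(s^{m-1}|H|)^{-D}=|\cD|^k\nu_0(\cX).\qedhere
\]
\end{proof}

\begin{cor}\label{cor:CL}
If $\varpi^{t-1}H=0$, then $\mu_N(H)$ converges in density to $\eta/|\Aut H|$.
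\end{cor}
\begin{proof}
We follow \cite[\S8]{EVW}. Pass to a set of density one along which all the limits of Lemma \ref{lem:moments} hold, and let $\mu$ be a pointwise limit of a subsequence of the $\mu_N$. The function $|H'|\Inj(H,H')\le|\Hom(H\oplus\cO/\varpi^t,H')|$ of $H'$ has bounded integrals. So no mass escapes, and $\sum_{H'}\mu(H')\Inj(H,H')=1$ for every finite $\cO/\varpi^t$-module $H$.

The function $w(H)=\mu(H)|\Aut H|$ is therefore bounded by $1$, and satisfies
\[
w(H)+\sum_{H'\not\cong H}\frac{\Inj(H,H')}{|\Aut H'|}\,w(H')=1 .
\]
By \cite{CL}, the sum of $\Inj(H,H')/|\Aut H'|$ over all finite $\cO$-modules $H'$ is $1/\eta$. Since $s\ge3$, we have $1/\eta-1<1$, so the system has only one bounded solution. The same identity provides a solution: the law of $H'[\varpi^t]$, when $H'$ is chosen with probability $\eta/|\Aut H'|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
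We have $\nu(\cX)=\nu_0(\cX)/|\cD|$. So (2) follows from Lemma \ref{lem:hensel} and Corollary \ref{cor:CL}.

For (1), let $T$ be large. By Lemma \ref{lem:bezout}, the terms with $|\Sha(\rho)|>T$ contribute at most a constant times
\[
T^{-1/2}\cdot2^{-|N^*|}\sum_{M\subset N^*}V(r(M)).
\]
By \eqref{eq:tight}, this is at most $T^{-1/4}$ outside a set of upper density $O(T^{-1/4})$. The other terms involve finitely many $H$, and are given by (2). It remains to let $T\to\infty$ and to use the identity \cite{CL}
\[
\sum_H\frac1{|H|^2|\Aut H|}=\prod_{i\ge3}(1-s^{-i})^{-1}.\qedhere
\]
\end{proof}

\subsection{Hilbert modular forms}\label{subsec:hilbert}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Take $G=\PGL_2$. Since $p$ is odd, lifts of $\rhobar$ with determinant $\psi\varepsilon^{-1}$ are the same as lifts of its projectivisation, which is large by Lemma \ref{lem:gl2}. The two definitions of $N^*$ agree. The ring $R_M$ is generated by traces, so a deformation to $\cO$ is full exactly when its Frobenius traces generate $\cO$.

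The space $\cX_v$ is a compact manifold of dimension $3+[F_v:\Q_p]$ if $v|p$, and of dimension $3$ otherwise \cite{Kis08,BG}. As $\rhobar$ is totally odd, $h_\infty=[F:\Q]$. So $\cX$ has dimension $D$, and Theorem \ref{thm:main} applies. It remains to match the two sets $\cF(N)$.

Let $f\in\cF(N)$, and let $q\notin S$ be a prime at which $f$ ramifies. The existence of a ramified lift forces $H^0(G_q,\g(-1))\ne0$. Since $\NN q\not\equiv\pm1\bmod p$, this means that $q\in N^*$. By Lemma \ref{lem:local} we have $a_q(\rho_f)=0$. So $f$ gives a pair $(M,\rho_f)$, where $M$ is the set of such $q$.

Conversely, let $(M,\rho)$ be a pair. We use the modularity lifting theorem of Kisin and Gee \cite{Kis09,Gee}, completed by \cite{BLGG}, on which \cite{GK} is also based. It states that if $p\ge7$, $\rhobar$ is modular and $\rhobar|_{G_{F(\zeta_p)}}$ is absolutely irreducible, then every finitely ramified, potentially Barsotti--Tate lift with determinant $\psi\varepsilon^{-1}$ comes from a Hilbert newform of parallel weight two. So $\rho=\rho_f$. The local components of $f$ are generic, so the Frobenius eigenvalues at an unramified prime $q\nmid p$ cannot have ratio $\NN q$. Hence $f$ ramifies at every prime of $M$, and we have a bijection.

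Finally, the tangent space to $\cX_v$ at $\rho_f$ consists of the cocycles whose classes lie in $H^1_f(G_v,\ad^0\rho_f\otimes E)$. The same holds for the formally smooth conditions outside $S$. (At $q\in M$ the whole of $H^1(G_q,\ad^0\rho_f\otimes E)$ vanishes.) So $\Sel(\rho_f)$ is the Bloch--Kato Selmer group, and $\Sha(\rho_f)=\Sha(f)$.
\end{proof}

\appendix
\section{The Chebotarev theorem for most levels}\label{app}

Write $\Delta_K$ for the absolute discriminant of a number field $K$. The following is \cite[Definition 1.8 and Theorem 1.9]{LOS}, with $\epsilon=1/(8d)$.

\begin{athm}[Lemke Oliver--Smith]\label{thm:LOS}
Fix $F$ and $d\ge2$. There is a constant $c>0$, and a set of Galois extensions of $F$ of degree at most $d$, called \emph{bad}, with the following properties. The number of bad fields with $\Delta_K\le Z$ is $O(Z^{1/(4d)})$. If $K\ne F$ is Galois of degree at most $d$ and is not bad, then every faithful irreducible character $\chi$ of $\Gal(K/F)$ satisfies
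\[
\Bigl|\sum_{\NN q\le H}\chi(\Frob_q)\Bigr|\le H\exp(-c\sqrt{\log H})\qquad\text{for }H\ge\max\bigl(3,(\log\Delta_K)^{2+4d^2}\bigr),
\]
where the sum is over unramified primes.
\end{athm}

\begin{proof}[Proof of Proposition \ref{prop:good}]
We may assume that $d\ge2$. Consider, for a non-trivial irreducible character $\chi$, the estimate
\begin{equation}\label{eq:cheb}
\Bigl|\sum_{\NN q\le H}\chi(\Frob_q)\Bigr|\le H\exp\bigl(-(\log X_0)^{1/3}\bigr)\qquad\text{for all }H\ge X_0 .
\end{equation}
For a fixed field it holds once $X$ is large, by the classical error term in the Chebotarev theorem. Choose $Z_X\to\infty$ so slowly that it holds for all Galois extensions of degree at most $d$ with $\Delta_K\le Z_X$. Call $K$ \emph{exceptional} if it is bad and $\Delta_K>Z_X$. Call $M$ \emph{good} if no exceptional field is unramified outside $S_0\cup M$.

Let $\mathfrak r_K$ be the product of the primes outside $S_0$ which ramify in $K$. If $[K:F]\le d$, then $\Delta_K=O((\NN\mathfrak r_K)^d)$.

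(1) Each non-trivial irreducible character of $\Gal(K/F)$ is faithful on the group of a subfield. This subfield is not exceptional, and the logarithm of its discriminant is $O(\log X)$. As $X_0$ exceeds every power of $\log X$, the estimate \eqref{eq:cheb} holds for all these characters. The saving in \eqref{eq:cheb} is negligible, while the interval $(H,H(1+1/\log X)]$ contains $\gg H/(\log X)^2$ primes of $F$. Orthogonality of characters gives (1). Taking $K=L$, we also see that a cell at height $H$ has at least $H^{2/3}$ elements.

(2) Consider the exceptional fields unramified outside $S_0$ and two primes of a cell at height $H$. They have discriminant $O(H^{2d})$, so there are $O(H^{1/2})$ of them. For large $X$ each of them has $\mathfrak r_K\ne1$, so a pair which is not good contains one of $O(H^{1/2})$ primes. The probability in question is therefore $O(H^{-1/6})$, which is negligible.

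(3) The proportion of $N$ for which $N^*$ is not good is at most a constant times
\[
\sum_{K\text{ exceptional}}\frac1{\NN\mathfrak r_K}\ll\sum_{K\text{ exceptional}}\Delta_K^{-1/d}\ll Z_X^{-3/(4d)} .
\]

(4) Let $2\kappa$ be the density of $\cP$. By the Tur\'an--Kubilius inequality, all but $o(X)$ ideals have at most $\ell^{2/3}$ prime factors of norm at most $X_0$, and between $\kappa\ell$ and $2\ell$ larger prime factors in $\cP$. The proportion of ideals divisible by a product of two primes from one cell, equal or not, is at most a constant times
\[
\sum_I\Bigl(\sum_{q\in I}\frac1{\NN q}\Bigr)^2\ll\frac{\ell}{\log X}.
\]
Discard these exceptions. The class of a remaining ideal $N$ is obtained by letting each of its prime factors which lies in a cell run over that cell. Within a class the norm varies by a factor of at most $(1+1/\log X)^{2\ell}=1+o(1)$. So we lose only $o(X)$ further ideals by discarding the classes which contain an ideal of norm greater than $X$. The remaining classes are the required ones.
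\end{proof}

\end{document}
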